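\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{prob}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\qed}{\hspace*{\fill}\rule{7pt}{7pt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\epsilon}

\title{The Exponent of a Large Blowup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Among graphs of a given edge density, random graphs have the fewest copies of $K_{t,t}$. Shapira and Yuster conjectured an analogue for triangles: triangle density $\gamma$ should force $K_{t,t,t}$-density at least $\gamma^{t^2}$. They proved this, up to a small error in the exponent, for some value of $t$ depending on the graph.

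We determine the true exponent to within $13\%$. For fixed $\gamma$ and {\em every} large $t$, the $K_{t,t,t}$-density is at least $\gamma^{(5/4+o(1))t^2}$, and for small $\gamma$ it can be as low as $\gamma^{1.11t^2}$. The corresponding constant lies between $1.29$ and $4/3$ for $K_4$, lies between $h/5$ and $h-1$ for $K_h$, and equals $1$ for triangle-free graphs. It follows that a large $n$-vertex graph of triangle density $\gamma$ contains $K_{t,t,t}$ with $t=(4/5-o(1))\log_{1/\gamma}n$, which is optimal up to an absolute constant factor. We also prove the conjecture of Shapira and Yuster on skewed blowups.
\end{abstract}

\section{Introduction}\label{intro}

Many questions in extremal graph theory ask how the density of one fixed graph constrains the density of another. We study the case in which the second graph is a blowup of the first.

We begin with notation. The {\em $H$-density} $d_H(G)$ is the probability that a uniformly random map $V(H)\to V(G)$ is a homomorphism. If $H$ has vertex set $[h]$, the {\em blowup} $H(a_1,\ldots,a_h)$ has an independent set of size $a_v$ for each vertex $v$ of $H$ and a complete bipartite graph for each edge of $H$. We write $H[t]=H(t,\ldots,t)$. For a blowup $B$ of $H$, let $f_B(\gamma)$ be the infimum of $d_B(G)$ over all graphs with $d_H(G)\ge\gamma$. If $H$ has an edge, random graphs show that $f_{H[t]}(\gamma)\le\gamma^{t^2}$, and equality holds when $H=K_2$. Shapira and Yuster \cite{SY} raised the following question.

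\begin{prob}\label{mainprob}
How small is $f_B(\gamma)$? Is it attained by random graphs?
\end{prob}

They conjectured that $f_{K_{t,t,t}}(\gamma)=\gamma^{t^2}$ for all $t\ge2$. As evidence, they showed that every large graph of triangle density $\gamma$ has $K_{t,t,t}$-density at least $\gamma^{(1+\delta)t^2}$ for {\em some} $2\le t\le T(\gamma,\delta)$. The bounds available for a prescribed $t$ are much weaker. Convexity gives $\gamma^{t^3}$, Alon (see \cite{SY}) obtained $\gamma^{t^2/\gamma^2}$, and the recent proof of the hypergraph blowup theorem by Mubayi \cite{M} gives $2^{-3t^2/\gamma}$.

Problem \ref{mainprob} is closely tied to Nikiforov's theorem \cite{N1,N2}, by which an $n$-vertex graph with $d_H(G)\ge\gamma$ contains $H[t]$ with $t\ge(\lambda_H(\gamma)-o(1))\log n$ for some $\lambda_H(\gamma)>0$. Random graphs show that $\lambda_H(\gamma)=O_H(1/\log(1/\gamma))$, and it was conjectured in \cite{SY} that this is the truth for triangles. After work of R\"odl and Schacht \cite{RS} and of Fox, Luo and Wigderson \cite{FLW}, the best general lower bound is $\gamma^{1/2+o(1)}$, due to Fox, Wigderson and Zhou \cite{FWZ}. Gir\~ao, Hunter and Wigderson \cite{GHW} proved the logarithmic bound for triangle-free $H$, with a constant that decays exponentially in $h$.

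\subsection{Balanced blowups and the main results}

Our main result shows that the conjectured exponent $t^2$ is wrong, but only by a small constant factor.

\begin{theo}\label{triangle}
For all $0<\gamma,\delta<1$ and all sufficiently large $t$,
$$f_{K_{t,t,t}}(\gamma)\ge\gamma^{(5/4+\delta)t^2}.$$
If $\gamma$ is smaller than a certain absolute constant, then for all sufficiently large $t$,
$$f_{K_{t,t,t}}(\gamma)\le\gamma^{1.11t^2}.$$
\end{theo}

Both halves are special cases of more general statements. Let $\tau(H)$ be the largest number of triangles of $H$ that share an edge. Set
$$c(K_3)=5/4,\qquad c(K_4)=4/3,\qquad c(H)=1+\tau(H)\ \mbox{ for every other }H.$$

\begin{theo}\label{lower}
For every graph $H$ with an edge and all $0<\gamma,\delta<1$, there is a $t_0$ such that $f_{H[t]}(\gamma)\ge\gamma^{(c(H)+\delta)t^2}$ for every $t\ge t_0$.
\end{theo}

\begin{theo}\label{upper}
For $h\ge3$ let
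$$\kappa_h=\sup_{0<z<1}\ \frac{\binom h2z^2}{-\ln\big((1+(h-1)z)(1-z)^{h-1}\big)}\;.$$
For every $\delta>0$ there is a $\gamma_0>0$ such that if $0<\gamma<\gamma_0$, then $f_{K_h[t]}(\gamma)\le\gamma^{(\kappa_h-\delta)t^2}$ for all sufficiently large $t$.
\end{theo}

The choices $z=1/3$, $z=0.45$ and $z=0.7$ give $\kappa_3>1.1107$, $\kappa_4>1.293$ and $\kappa_h>h/5$ respectively. Theorem \ref{triangle} follows, and for $K_4$ the two exponents differ by less than $4\%$. For $K_h$ the correct exponent has order $ht^2$, so random graphs are off by an unbounded factor. For triangle-free $H$ the exponent is $(1+o(1))t^2$.

Theorem \ref{lower} also gives the optimal dependence on $\gamma$ in Nikiforov's theorem, with an explicit constant.

\begin{coro}\label{nik}
Fix $H$ and $0<\gamma<1$. Every $n$-vertex graph with $d_H(G)\ge\gamma$ contains $H[t]$ with $t=(1/c(H)-o(1))\log_{1/\gamma}n$.
\end{coro}

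We do not determine the exact constant for any graph that contains a triangle. Also, $t_0$ depends on $\gamma$, so Theorem \ref{lower} says nothing when $t$ is fixed and $\gamma\to0$.

\subsection{Skewed blowups}

Shapira and Yuster also conjectured that random graphs can be beaten by a power of $\gamma$ for every unbalanced blowup of a triangle. They further asked whether a graph whose $H$-density and $B$-density match those of $G(n,p)$ must be quasi-random. A simple example settles both questions for triangles, and refutes the balanced conjecture for each $t\ge2$.

\begin{theo}\label{small}
Let $B\ne K_3$ be a blowup of $K_3$ with $m$ edges. There is an $\eps>0$ such that $f_B(\gamma)\le\gamma^{m/3+\eps}$ for all $\gamma\le1/9$. Moreover, for some $0<p<1$ there is a sequence of graphs that is not quasi-random and in which the densities of $K_3$ and $B$ tend to $p^3$ and $p^m$.
\end{theo}

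\subsection{Organization}

Section \ref{large} proves Theorem \ref{lower} and Corollary \ref{nik}. It uses neither the Regularity Lemma nor any earlier theorem on blowups. Section \ref{few} contains the constructions for Theorems \ref{upper} and \ref{small}. Section \ref{open} lists some open problems.

\section{The Density of Large Symmetric Blowups}\label{large}

\subsection{Background}

All probability spaces in this section are finite, and $\|\cdot\|_j$ is the $L^j$ norm. A {\em density} is a nonnegative function of mean $1$. By Jensen's inequality, a density $\mu$ and a positive function $F$ satisfy
\begin{equation}\label{gibbs}
\E[\mu\ln F]\le\E[\mu\ln\mu]+\ln\E F.
\end{equation}

Let $\xi$ and $\zeta$ map probability spaces $X$ and $Y$ into the same Euclidean space. Their {\em Gram kernels} are $A(x,x')=\langle\xi(x),\xi(x')\rangle$ and $B(y,y')=\langle\zeta(y),\zeta(y')\rangle$. For real functions $p,q$ and an integer $j\ge0$, we have
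$$\E[p(x)q(y)\langle\xi(x),\zeta(y)\rangle^j]=\langle\E[p\,\xi^{\otimes j}],\E[q\,\zeta^{\otimes j}]\rangle.$$
Abbreviating $p(x)p(x')$ to $pp'$, we obtain
\begin{equation}\label{gram}
\E[pp'A^j]\ge0\qquad\mbox{and}\qquad \big(\E[pq\langle\xi,\zeta\rangle^j]\big)^2\le\E[pp'A^j]\;\E[qq'B^j].
\end{equation}
This is the positivity principle of Kelley and Meka \cite{KM}, which was applied to graphs in \cite{KLM}. A similar use of it appears in \cite{BB}.

Finally, write $\Sigma(D)$ for the sum of the cubes of the singular values of an operator $D$. H\"older's inequality for Schatten norms and the AM--GM inequality give
\begin{equation}\label{schatten}
3\,|{\rm tr}(D_1D_2D_3)|\le\Sigma(D_1)+\Sigma(D_2)+\Sigma(D_3).
\end{equation}

\subsection{Main Idea and Main Obstacle}

As in \cite{FWZ}, we build the blowup one vertex at a time while tracking an energy. Fix $H$, put $c=c(H)$, and let $G$ be a graph on a set $V$ of $n$ vertices. For $y\in V^h$, let $1_H(y)$ be the indicator that $y$ is a homomorphism from $H$ to $G$. A {\em frame} is a tuple $S=(S_1,\ldots,S_h)$ of subsets of $V$, which we think of as the candidates for each class. If $x$ is placed in class $v$, the new frame $S^{v,x}$ is obtained by replacing $S_u$ with $S_u\cap N_G(x)$ for each neighbor $u$ of $v$ in $H$.

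For $\theta>1$ define
\begin{equation}\label{norm}
\cN_\theta(S)=\max_\alpha\ \sum_{y}1_H(y)\prod_{v=1}^h\alpha_v(y_v)^{1-1/\theta}\,n^{-1/\theta},
\end{equation}
where each $\alpha_v$ ranges over the probability distributions on $S_v$. If some $S_v$ is empty, set $\cN_\theta(S)=0$. H\"older's inequality gives $\cN_\theta(S)\le1$, and uniform distributions give $\cN_\theta(V,\ldots,V)\ge d_H(G)$. For real $s>1$, the {\em energy} of $S$ is
$$\cE_s(S)=\cN_{cs}(S)^{cs^2}.$$
It is our estimate for the density of ways to add $s$ more vertices to each class. The following lemma says that this estimate survives one step.

\begin{lemma}\label{key}
For all $\eta,\eps>0$ there is an $s_*=s_*(H,\eta,\eps)$ such that if $s\ge s_*$ and $\cN_{cs}(S)\ge\eta$, then
$$\prod_{v=1}^h\Big(\frac1n\sum_{x\in S_v}\cE_{s-1/h}(S^{v,x})\Big)^{1/h}\ge e^{-\eps s}\,\cE_s(S).$$
\end{lemma}

The obstacle is that the neighborhood of a new vertex may be sparser than average. At a maximizer of (\ref{norm}) the relative loss is $O(1/s)$, but the direct estimate for the implied constant is a power of $1/\gamma$. We need a logarithm, with a specific coefficient.

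Two observations provide this. First, by (\ref{gram}), a loss between two classes forces an excess of large codegrees inside those classes. Second, such an excess can be exploited. When $x$ is placed in class $v$, we bias the remaining candidates of {\em the same class} towards vertices with large codegree with $x$. The first observation alone gives the constant $1+\tau(H)$. The two together give $5/4$ and $4/3$.

\subsection{Some preliminary lemmas}

Let $A$ be a Gram kernel on $X$, let $\beta:X\to\mathbb R$ have mean zero, and let $R>0$. Write $\bar A=\max(-R,\min(A,R))$, and define
\begin{equation}\label{tilt}
g(x)=\ln\E_{x'}e^{\bar A(x,x')+\beta(x')},\qquad \cG(A,\beta)=\E g,\qquad \pi_x(x')=e^{\bar A(x,x')+\beta(x')-g(x)}.
\end{equation}
Each $\pi_x$ is a density. Part (a) of the next lemma is the first observation above, and part (b) is the second.

\begin{lemma}\label{reflect}
Given $\eps>0$ and constants $C,C_1,C_2,\ldots$, there are $J$ and $R\ge1/\eps$ with the following property. Let $\mu$ be a density on $X\times Y$ with both marginals identically $1$ and $\|\mu\|_2\le C$. Let $\xi,\zeta$ have Gram kernels $A,B$ with $\|A\|_j,\|B\|_j\le C_j$ for $j\le J$. Let $\beta,\beta'$ be functions on $X,Y$ of mean zero and absolute value at most $C$. Then
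\begin{itemize}
\item[(a)] $-\E[\mu\langle\xi,\zeta\rangle]\le\E[\mu\ln\mu]+\frac12\cG(A,\beta)+\frac12\cG(B,\beta')+\eps$;
\item[(b)] $\cG(A,\beta)\ge-\eps$, and $\E_{x,x'}\big[\pi_x(x')\big(A(x,x')+\beta(x')-\ln\pi_x(x')\big)\big]\ge\cG(A,\beta)-\eps$.
\end{itemize}
\end{lemma}

\paragraph{Proof:}
We choose constants $M$, $d$ and $R$, in this order. By Jensen's inequality, $g(x)\ge\E_{x'}\bar A\ge-\E_{x'}|A|$. Hence the positive part of $\beta-g$ is bounded in $L^2$, independently of $R$. So for $M$ large, the function $p=\min(e^{(\beta-g)/2},M)$ satisfies
\begin{equation}\label{logp}
\E\ln p\ge-\tfrac12\cG(A,\beta)-\eps/4.
\end{equation}
The AM--GM inequality gives $pp'\le\frac12\big(e^{\beta(x')-g(x)}+e^{\beta(x)-g(x')}\big)$. Since $\bar A$ is symmetric, it follows that $\E[pp'e^{\bar A}]\le1$. Define $q$ on $Y$ in the same way, using $B$ and $\beta'$.

Let $e_d(z)=\sum_{j\le d}z^j/j!$ with $d$ even, and put $\Phi=\langle\xi,\zeta\rangle$. We have $e_d(z)\ge e^z$ for $z\le0$ and $e_d(z)\ge1$ for $z\ge0$. Also, $\ln e_d(z)\to z$ uniformly on bounded intervals as $d\to\infty$. By (\ref{gram}), $\E[\mu\Phi^2]\le\|\mu\|_2\|\Phi\|_4^2\le CC_4^2$. We can therefore choose $d\ge2$ so that
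\begin{equation}\label{logphi}
\E[\mu\ln e_d(-\Phi)]\ge-\E[\mu\Phi]-\eps/4.
\end{equation}

Set $J=d+2$. As $d+1$ is odd, $e_{d+1}(z)\le e^z$ for all real $z$. Thus, for $R$ large,
$$\E[pp'e_{d+1}(A)]\le\E[pp'e^{\bar A}]+M^2\,\E[e_{d+1}(A)1_{A>R}]\le1+\eps/4,$$
and likewise for $q$ and $B$. Applying (\ref{gram}) term by term, and then Cauchy--Schwarz to the sum over $j$, gives
$$\E[pq\,e_d(-\Phi)]\le\big(\E[pp'e_{d+1}(A)]\;\E[qq'e_{d+1}(B)]\big)^{1/2}\le1+\eps/4.$$
Now apply (\ref{gibbs}) with $F=pq\,e_d(-\Phi)$. Since the marginals of $\mu$ are $1$, part (a) follows from (\ref{logphi}), (\ref{logp}) and the analogue of (\ref{logp}) for $q$.

For (b), note that $\E A\ge0$, so $\cG(A,\beta)\ge\E\bar A\ge-C_2^2/R$. The expectation in (b) equals $\cG(A,\beta)+\E[\pi(A-\bar A)]$. The last integrand is negative only where $A<-R$, and there $\pi\le e^C$ because $g\ge-R$. So the last term is at least $-e^CC_2^2/R$. Both errors are at most $\eps$ for $R$ large. $\qed$

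\bigskip

We now describe a maximizer of (\ref{norm}). Let $\theta=cs$ and suppose that $\cN=\cN_\theta(S)\ge\eta$. Until the end of Subsection \ref{step}, asymptotic notation refers to $s\to\infty$ and is uniform in $G$ and $S$. It may depend on $H$, $\eta$ and other fixed parameters. A function is {\em tame} if its $L^j$ norm is $O(1)$ for each fixed $j$. Products and marginals of tame functions are tame.

Fix a maximizer $\alpha$. From now on, variables belonging to class $v$ range over the support of $\alpha_v$ and have law $\alpha_v$, and distinct variables are independent. Define
$$b_v(x)=(n\alpha_v(x))^{-1/\theta},\qquad \omega(y)=\cN^{-1}\,1_H(y)\prod_vb_v(y_v),\qquad r=\frac{\theta}{\theta-1}.$$
Then $\omega$ is a density. For $Q\subseteq[h]$, we write $\omega_Q$ for its marginal on the coordinates in $Q$. Comparing $\alpha$ with the distributions proportional to $\psi_v^r\alpha_v$ shows that, for all nonnegative functions $\psi_v$,
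\begin{equation}\label{hyper}
\E\Big[\omega\prod_v\psi_v(y_v)\Big]\le\prod_v\|\psi_v\|_r.
\end{equation}
By duality $\|\omega_v\|_\theta\le1=\|\omega_v\|_1$, so $\omega_v\equiv1$.

Since $\E b_v^\theta\le1$, we have $\|\omega\|_j\le1/\eta$ for $j\le\theta$. Moreover, $1=\omega_v(x)\le b_v(x)/\eta$, so $b_v\ge\eta$. Thus $\omega$ and $\ln b_v$ are tame.

For an edge $uv$ of $H$ and a triangle $uvw$ of $H$, put
$$\mu_{uv}=\omega_{\{u,v\}},\qquad D_{uv}=\mu_{uv}-1,\qquad I_{uv}=\E[\mu_{uv}\ln\mu_{uv}]\ge0,$$
$$K_v^u(x,x')=\E_y[D_{uv}(y,x)D_{uv}(y,x')],\qquad \Delta_{uvw}=\E[D_{uv}D_{vw}D_{uw}].$$
The kernel $D_{uv}$ has mean zero in each variable, and $K_v^u$ is a Gram kernel on class $v$. Let $I$ be the sum of $I_{uv}$ over the edges of $H$, and let $\Delta$ be the sum of $\Delta_{uvw}$ over its triangles.

\begin{lemma}\label{structure}
The following hold.
\begin{itemize}
\item[(i)] $\|K_v^u\|_j=O(1/s)$ for every fixed $j$, and $\Delta_{uvw}=O(1/s)$.
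\item[(ii)] For fixed $R$, we have $\cG(\theta K_v^u,0)\le I_{uv}+e^{-R}+o(1)$.
\item[(iii)] For every $Q\subseteq[h]$, we have $\|\omega_Q-\prod_{e\subseteq Q}\mu_e\|_2=o(1)$, where $e$ ranges over edges of $H$.
\item[(iv)] For all real functions $\psi_v$, we have $|\E[\omega\prod_v\psi_v]-\prod_v\E\psi_v|\le o(1)\prod_v\|\psi_v\|_4$.
\item[(v)] $\E[\omega\ln\omega]\ge I-o(1)$.
\end{itemize}
\end{lemma}

\paragraph{Proof:}
Write $K=K_v^u$, $\mu=\mu_{uv}$ and $\mu_x=\mu(\cdot,x)$. Then $1+K(x,x')=\E[\mu_x\mu_{x'}]\ge0$. By (\ref{hyper}) and duality, followed by interpolation between $L^1$ and $L^2$,
\begin{equation}\label{row}
\E_{x'}(1+K(x,x'))^\theta\le\|\mu_x\|_r^\theta\le\|\mu_x\|_2^2.
\end{equation}
Since $\|\mu_x\|_r\ge1$, it follows that $\E(1+K)^k\le\eta^{-2}$ for $k=\lfloor\theta\rfloor$. All moments of $K$ are nonnegative by (\ref{gram}), so $\binom kj\E K^j\le\eta^{-2}$. Taking $j$ even proves the first claim in (i). For the second, Cauchy--Schwarz and (\ref{gram}) give $\Delta_{uvw}^2\le\|D_{uv}\|_2^2\|K_u^w\|_2\|K_v^w\|_2$.

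For (ii), let $A=\theta K$. Pointwise, $e^{\bar A}\le e^{-R}+(1+o(1))(1+K)^\theta$. So (\ref{row}) gives $g(x)\le\theta\ln\|\mu_x\|_r+e^{-R}+o(1)$. Furthermore,
$$\E_x\big[\theta\ln\|\mu_x\|_r\big]\le(\theta-1)\,\E\big[\mu(\mu^{1/(\theta-1)}-1)\big]=I_{uv}+o(1),$$
where the last step uses Taylor's theorem and the tameness of $\mu$.

We next record a counting estimate. Let $F$ be a fixed simple graph with a homomorphism to $H$. Give each vertex $i$ of $F$ a variable from the corresponding class and a function $\psi_i$ of that variable. Give each edge of $F$ the corresponding kernel $\mu_e$. Then
\begin{equation}\label{count}
\Big|\E\Big[\prod_{e\in E(F)}\mu_e\prod_i\psi_i\Big]-\prod_i\E\psi_i\Big|\le o(1)\prod_i\|\psi_i\|_4.
\end{equation}
To see this, replace the kernels by $1$, one at a time. At each step, fix all variables outside the current edge $e$. The remaining factors form a function of one endpoint times a function of the other. So the error is at most the operator norm of $D_e$ times the $L^2$ norm of the product of the remaining factors. That operator norm is at most $\|K\|_2^{1/2}=o(1)$ for the corresponding kernel $K$, and (\ref{count}) follows by H\"older's inequality.

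Let $\nu=\prod_{e\in E(H)}\mu_e$. Its marginal on $Q$ is $\nu_Q=\chi_Q\prod_{e\subseteq Q}\mu_e$, where $\chi_Q$ is the average of $\prod_{e\not\subseteq Q}\mu_e$ over the variables outside $Q$. Both $\E\chi_Q$ and $\E\chi_Q^2$ have the form considered in (\ref{count}), so $\|\chi_Q-1\|_2=o(1)$. By tameness, $\|\nu_Q-\prod_{e\subseteq Q}\mu_e\|_2=o(1)$.

The functions $\omega$ and $\nu$ have the same support, namely the set of homomorphisms. On this set, $\ln(\omega/\nu)=\sum_v\ln b_v-\ln\cN-\sum_e\ln\mu_e$. Therefore
$$\E\Big[(\omega-\nu)\ln\frac\omega\nu\Big]=\sum_v\E[(1-\nu_v)\ln b_v]-(1-\E\nu)\ln\cN-\sum_e\E[(1-\chi_e)\mu_e\ln\mu_e]=o(1).$$
Since $(a-b)\ln(a/b)\ge(a-b)^2/(a+b)$, Cauchy--Schwarz gives $\|\omega-\nu\|_1=o(1)$. Tameness improves this to $\|\omega-\nu\|_2=o(1)$. This proves (iii), and together with (\ref{count}) it proves (iv). Finally, $\E[\omega\ln\omega]-I=\E[\omega\ln(\omega/\nu)]\ge\E[\omega-\nu]=o(1)$, which is (v). $\qed$

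\bigskip

The last preliminary lemma computes the effect of a new vertex on the $H$-density. Fix a class $v$. For each $x$ in that class, let $\pi_x$ be a positive density on the same class, and assume that $\pi_x(x')=O(1)$ uniformly. Define
$$\phi_{u,x}=\begin{cases}\mu_{uv}(\cdot,x)&\mbox{if $uv\in E(H)$,}\\ \pi_x&\mbox{if $u=v$,}\\ 1&\mbox{otherwise,}\end{cases}
\qquad\quad P(x,y)=\omega(y)\prod_u\phi_{u,x}(y_u).$$
Note that $\phi_{u,x}\alpha_u$ is a probability distribution on the $u$th set of $S^{v,x}$. Let $A_v=\theta\sum_{u\sim v}K_v^u$, and let $\Delta_v$ be the sum of $\Delta_{uvw}$ over the triangles containing $v$.

\begin{lemma}\label{expand}
We have $\theta(\E P-1)=\E_{x,x'}[\pi_x(x')A_v(x,x')]+\theta\Delta_v+o(1)$.
\end{lemma}

\paragraph{Proof:}
Expanding $\phi_{u,x}=1+D_{uv}(\cdot,x)$ gives $\E P=\sum_{Q\subseteq N_H(v)}\E[\omega F_Q]$, where
$$F_Q(y)=\E_x\Big[\pi_x(y_v)\prod_{u\in Q}D_{uv}(y_u,x)\Big].$$
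The empty set contributes exactly $1$, and $Q=\{u\}$ contributes exactly $\E[\pi K_v^u]$. By Lemma \ref{structure}(i),
$$\|F_Q\|_2^2=\E_{x,x'}\Big[\langle\pi_x,\pi_{x'}\rangle\prod_{u\in Q}K_v^u(x,x')\Big]=O(s^{-|Q|}).$$
So the sets with $|Q|\ge3$ contribute $O(s^{-3/2})$.

Let $Q=\{u,w\}$. Put $D=D_{uw}$ if $uw$ is an edge of $H$, and $D=0$ otherwise. Since $\|F_Q\|_2=O(1/s)$, Lemma \ref{structure}(iii) allows us to replace $\omega$ by $\mu_{uv}\mu_{wv}(1+D)$, at a cost of $o(1/s)$. Write $f_x=D_{uv}(\cdot,x)$ and $f'_x=D_{wv}(\cdot,x)$. The resulting expression is
$$\E_{x,z}\Big[\pi_x(z)\Big(K_v^u(x,z)K_v^w(x,z)+\big\langle f_x+f_xf_z,\;D(f'_x+f'_xf'_z)\big\rangle\Big)\Big].$$
The first term is $O(s^{-2})$. If $uw$ is an edge, then
$$\E_{x,z}\|D^{\top}(f_xf_z)\|_2^2=\E\big[K_u^w\,(K_u^v)^2\big]=O(s^{-3}),$$
and the same bound holds for $D(f'_xf'_z)$. By Cauchy--Schwarz, the terms involving $f_xf_z$ or $f'_xf'_z$ therefore contribute $O(s^{-3/2})$. What remains is $\E_x\langle f_x,Df'_x\rangle$, which is $\Delta_{uvw}$ if $uvw$ is a triangle and $0$ otherwise. $\qed$

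\subsection{Proof of Lemma \ref{key}}\label{step}

Put $\ell_v=\E\ln b_v$, so that $\E[\omega\ln\omega]=\ln(1/\cN)+\sum_v\ell_v$. Let $\beta_v$ be the function $\frac ch\ln\min(b_v,2)$ minus its mean. Then $|\beta_v|=O(1)$ pointwise. Since $\Pr[b_v>2]\le2^{-\theta}$, we have $\|\frac ch(\ln b_v-\ell_v)-\beta_v\|_2=o(1)$.

By Lemma \ref{structure}(i), there are constants $C,C_1,C_2,\ldots$, depending only on $H$ and $\eta$, such that for large $s$ the functions $\mu_e$, $\beta_v$, $\theta K_v^u$ and $A_v$ satisfy the bounds in Lemma \ref{reflect}. Fix the $R$ given by that lemma. Below, the constant in $O(\eps)$ depends only on $H$.

\paragraph{Step 1: the change in energy.}
Fix $v$ and densities $\pi_x$ as in Lemma \ref{expand}. Put $s'=s-1/h$, $\theta'=cs'$ and $\Theta'=cs'^2$, and let $\cE^v=\frac1n\sum_{x\in S_v}\cE_{s'}(S^{v,x})$. Using the distributions $\phi_{u,x}\alpha_u$ in (\ref{norm}) gives
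$$\cN_{\theta'}(S^{v,x})\ge\cN\cdot\E_y\Big[\omega\prod_u\phi_{u,x}^{1-1/\theta'}\,b_u^{1/(hs')}\Big].$$
Since $1/n=\alpha_v(x)b_v(x)^\theta$, the power mean inequality yields
\begin{equation}\label{energy}
\cE^v\ge\Big(\E_x\big[b_v(x)^{\theta/\Theta'}\cN_{\theta'}(S^{v,x})\big]\Big)^{\Theta'}\ge\cN^{\Theta'}\Big(\E\big[Pe^{\Xi/\theta'}\big]\Big)^{\Theta'},
\end{equation}
where, on the support of $P$,
$$\Xi=\frac{cs}{s'}\ln b_v(x)+\frac ch\sum_u\ln b_u(y_u)-\sum_u\ln\phi_{u,x}(y_u).$$
Apply Lemma \ref{structure}(iv) to each term of $\E_y[P\Xi]$ with $x$ fixed, and then average over $x$. All the functions involved are tame, so
$$\E[P\Xi]=c\ell_v+\frac ch\sum_u\ell_u-\sum_{u\sim v}I_{uv}+\E_{x,x'}\big[\pi_x(x')(\beta_v(x')-\ln\pi_x(x'))\big]+o(1).$$
Combining this with $e^z\ge1+z$ and Lemma \ref{expand}, we get $\E[Pe^{\Xi/\theta'}]\ge1+(Z_v-o(1))/\theta$, where
$$Z_v=c\ell_v+\frac ch\sum_u\ell_u-\sum_{u\sim v}I_{uv}+\theta\Delta_v+\Gamma_v,\qquad \Gamma_v=\E\big[\pi(A_v+\beta_v-\ln\pi)\big].$$
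Here $Z_v=O(1)$. We also have $cs^2-\Theta'=2cs/h+O(1)$. So (\ref{energy}) gives
$$\frac1s\ln\frac{\cE^v}{\cE_s(S)}\ge\frac{2c}h\ln\frac1\cN+Z_v-o(1).$$
Summing over $v$ and using Lemma \ref{structure}(v), we obtain
\begin{equation}\label{balance}
\frac1s\sum_v\ln\frac{\cE^v}{\cE_s(S)}\ \ge\ 2(c-1)I+3\theta\Delta+\sum_v\Gamma_v-o(1).
\end{equation}
Since $\eps$ is arbitrary, it suffices to choose the densities $\pi_x$ in each class so that the right side of (\ref{balance}) is at least $-O(\eps)-o(1)$.

\paragraph{Step 2: the constant $1+\tau(H)$.}
Take $\pi_x\equiv1$ in every class, so that $\Gamma_v=0$. For a triangle $uvw$, apply Lemma \ref{reflect}(a) to $\mu_{uv}$ with
$$\xi(x)=\sqrt\theta\,D_{uw}(x,\cdot),\qquad \zeta(y)=\sqrt\theta\,D_{vw}(y,\cdot),\qquad \beta=\beta'=0.$$
The Gram kernels are $\theta K_u^w$ and $\theta K_v^w$, and $\E[\mu_{uv}\langle\xi,\zeta\rangle]=\theta\Delta_{uvw}$. By Lemma \ref{structure}(ii),
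$$-\theta\Delta_{uvw}\le I_{uv}+\tfrac12(I_{uw}+I_{vw})+2\eps+o(1).$$
Summing over all triangles, and over the three edges of each, gives $-3\theta\Delta\le2\tau(H)I+O(\eps)+o(1)$. This is the required bound when $c=1+\tau(H)$.

\paragraph{Step 3: the constants $5/4$ and $4/3$.}
Now let $H=K_h$ with $h\in\{3,4\}$, so that $2(c-1)=\frac{h-2}{h-1}$. In class $v$, take the densities $\pi_x$ defined by (\ref{tilt}) with $A=A_v$ and $\beta=\beta_v$. They are at most $e^{2R+C}=O(1)$. Write $\cG_v=\cG(A_v,\beta_v)$. Lemma \ref{reflect}(b) gives $\Gamma_v\ge\cG_v-\eps$ and $\cG_v\ge-\eps$.

Fix an edge $uv$, and take a singular value decomposition $D_{uv}(x,y)=\sum_i\lambda_i\varphi_i(x)\varphi'_i(y)$ with $\lambda_i>0$. The singular vectors have mean zero, so $\E[\mu_{uv}\varphi_i\varphi'_i]=\lambda_i$. Define
$$\xi(x)=\sqrt\theta\,\Big(\big(D_{uw}(x,\cdot)\big)_{w\ne u,v},\ \big(\lambda_i\varphi_i(x)\big)_i\Big),\qquad
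\zeta(y)=\sqrt\theta\,\Big(\big(D_{vw}(y,\cdot)\big)_{w\ne u,v},\ \big(-\lambda_i\varphi'_i(y)\big)_i\Big).$$
The last blocks contribute $\theta K_u^v$ and $\theta K_v^u$ to the Gram kernels, which are therefore exactly $A_u$ and $A_v$. So Lemma \ref{reflect}(a), with $\beta=\beta_u$ and $\beta'=\beta_v$, gives
$$\theta\Big(\Sigma(D_{uv})-\sum_{w\ne u,v}\Delta_{uvw}\Big)\le I_{uv}+\tfrac12(\cG_u+\cG_v)+\eps.$$
Summing over the edges, we get
$$\theta\sum_e\Sigma(D_e)-3\theta\Delta\le I+\frac{h-1}2\sum_v\cG_v+O(\eps).$$
By (\ref{schatten}), $-3\Delta\le(h-2)\sum_e\Sigma(D_e)$. So the left side is at least $-3\theta\Delta\cdot\frac{h-1}{h-2}$, and
$$-3\theta\Delta\le\frac{h-2}{h-1}\,I+\frac{h-2}2\sum_v\cG_v+O(\eps)\le2(c-1)I+\sum_v\Gamma_v+O(\eps).$$
The last inequality uses $h\le4$ and $\cG_v\ge-\eps$. This is again the required bound. $\qed$

\subsection{Proof of Theorem \ref{lower}}

Let $d_H(G)\ge\gamma$. Choose $0<\eps<1$ so small that $\gamma^{c(1+\eps)^2}e^{-6h\eps}\ge\gamma^{c+\delta/2}$. Let $t$ be large, and put $\sigma=\gamma^{(c+\delta)t^2}$.

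A vector $k=(k_1,\ldots,k_h)$ of nonnegative integers will record how many vertices have been placed in each class. Let $\bar k$ be the mean of its entries, and define
$$s(k)=(1+\eps)t-\bar k,\qquad \Pi(k)=\sqrt t\,\sum_v(k_v-\bar k)^2.$$
The penalty $\Pi$ keeps the classes balanced. If $1_v$ denotes the $v$th unit vector, then $\frac1h\sum_v\Pi(k+1_v)\le\Pi(k)+\sqrt t$.

Consider the blowup of $H$ whose class $v$ has size $\max(t-k_v,0)$. Let $\rho(k,S)$ be the probability that a uniformly random map from this blowup to $V$ is a homomorphism that sends each class $v$ into $S_v$. For every $v$,
\begin{equation}\label{recursion}
\rho(k,S)\ge\frac1n\sum_{x\in S_v}\rho(k+1_v,S^{v,x}).
\end{equation}
This is an equality if $k_v<t$, and it holds by monotonicity otherwise.

We claim that whenever $s=s(k)\ge\eps t/2-1$, every frame $S$ satisfies
\begin{equation}\label{claim}
\rho(k,S)+\sigma\ge\cE_s(S)\exp\big(-\Pi(k)-3h\eps ts\big).
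\end{equation}
We use downward induction on $\sum_vk_v$. We may assume that the right side exceeds $\sigma$. Then $\cE_s(S)>\sigma$ and $\Pi(k)=O(t^2)$, so $|k_v-\bar k|=O(t^{3/4})$ for all $v$.

If $s\le\eps t/2$, it follows that $k_v\ge t$ for every $v$. Then $\rho(k,S)=1$ and (\ref{claim}) holds.

If $s>\eps t/2$, then $\cN_{cs}(S)\ge\eta$, where $\eta=\sigma^{4/(c\eps^2t^2)}$ does not depend on $t$. So Lemma \ref{key} applies. By (\ref{recursion}) and the induction hypothesis, for every $v$,
$$\rho(k,S)+\sigma\ge\exp\big(-\Pi(k+1_v)-3h\eps ts+3\eps t\big)\cdot\frac1n\sum_{x\in S_v}\cE_{s-1/h}(S^{v,x}).$$
Take the geometric mean over $v$ and apply Lemma \ref{key}. Since $\eps s+\sqrt t\le3\eps t$, this proves (\ref{claim}).

Finally, take $k=0$ and $S=(V,\ldots,V)$ in (\ref{claim}). We obtain
$$d_{H[t]}(G)+\sigma\ge\gamma^{c(1+\eps)^2t^2}e^{-6h\eps t^2}\ge\gamma^{(c+\delta/2)t^2}\ge2\sigma,$$
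and so $d_{H[t]}(G)\ge\sigma$. $\qed$

\paragraph{Proof of Corollary \ref{nik}:}
We use a standard count of degenerate homomorphisms; compare \cite{M}. Let $\rho=d_{H[t]}(G)$. We claim that a random map is a homomorphism identifying two given vertices with probability at most $\rho^{1-1/t}/n$.

Vertices in adjacent classes cannot be identified. In the other cases, expose the images of all classes except the one or two that contain the given vertices. Let $p$ be the product, over the unexposed classes, of the fraction of $V$ available to that class. Set $p=0$ if the exposed map is not a homomorphism. Then $\rho=\E p^t$, while the probability in question is at most $\E p^{t-1}/n\le\rho^{1-1/t}/n$.

Hence an injective homomorphism exists whenever $n\rho^{1/t}>\binom{ht}2$. By Theorem \ref{lower}, this holds for $t=\lfloor\log_{1/\gamma}n/(c+2\delta)\rfloor$ and large $n$. $\qed$

\section{Graphs with Few Blowups}\label{few}

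It is convenient to describe the examples as symmetric measurable kernels $W$ with values in $[0,1]$ on a probability space, with densities defined in the usual way. Sample $n$ points, and join each pair $x,y$ independently with probability $W(x,y)$. As $n\to\infty$, the densities of the resulting graph converge to those of $W$. Hence $d_H(W)\ge\gamma$ implies $f_B(\gamma)\le d_B(W)$. (In the case of equality, first increase $W$ slightly.)

The first construction joins Gaussian vectors that are negatively correlated. The fact that high-dimensional geometric graphs can have fewer cliques than random graphs underlies the Ramsey bound of Ma, Shen and Xie \cite{MSX}. Here the dimension is of order $t^2$.

\paragraph{Proof of Theorem \ref{upper}:}
Fix $0<z<1$, and put $m=\binom h2$ and $\Lambda=-\ln((1+(h-1)z)(1-z)^{h-1})>0$. Let $a>0$ be such that a standard normal variable is at most $-a$ with probability $(2\gamma)^{1/m}$. As $\gamma\to0$, we have $ma^2/2=(1+o(1))\ln(1/\gamma)$.

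Let $d=\lceil(mzat/\Lambda)^2\rceil$, and give $\mathbb R^d$ the standard Gaussian measure. Set $W(x,y)=1$ if $\langle x,y\rangle\le-a\sqrt d$, and $W(x,y)=0$ otherwise. For independent Gaussian vectors $x_1,\ldots,x_h$, the central limit theorem shows that the $m$ variables $\langle x_i,x_j\rangle/\sqrt d$ converge jointly to independent standard normals. So $d_{K_h}(W)\to2\gamma$ as $t\to\infty$.

Let $M$ be the adjacency matrix of $K_h[t]$. Its nonzero eigenvalues are $(h-1)t$, once, and $-t$, with multiplicity $h-1$. Thus ${\rm Id}+\frac ztM$ is positive definite and has determinant $e^{-\Lambda}$. We have $W(x,y)\le\exp(-\frac zt(\langle x,y\rangle+a\sqrt d))$. Multiplying over the $mt^2$ edges and evaluating the Gaussian integral in each coordinate gives
$$d_{K_h[t]}(W)\le\exp\Big(-mzat\sqrt d+\frac{\Lambda d}2\Big)=\exp\Big(-(1+o(1))\,\frac{mz^2}{\Lambda}\cdot\frac{ma^2}2\,t^2\Big)$$
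as $t\to\infty$. It remains to choose $z$ with $mz^2/\Lambda>\kappa_h-\delta/2$, and then to take $\gamma$ small. $\qed$

\bigskip

The second construction perturbs a constant kernel and takes tensor powers, in the spirit of Thomason's work on Ramsey multiplicity \cite{Th}.

\paragraph{Proof of Theorem \ref{small}:}
Let $B=K_{a_1,a_2,a_3}$. It has $N=a_1a_2a_3$ triangles, and $N>m/3$ because $B\ne K_3$. On the uniform space $\{-1,1\}$, let $W(x,y)=\frac12(1-\lambda xy)$ for a small $\lambda>0$. When the product over the edges of $B$ is expanded, only subgraphs with all degrees even contribute. Hence
$$\gamma_1:=d_{K_3}(W)=\tfrac18(1-\lambda^3),\qquad d_B(W)=2^{-m}\big(1-N\lambda^3+O(\lambda^4)\big).$$
For small $\lambda$ we therefore have $\gamma_1\ge1/9$ and $d_B(W)=\gamma_1^{m/3+2\eps}$ for some $\eps>0$.

Given $\gamma\le1/9$, let $k=\lfloor\log_{\gamma_1}\gamma\rfloor\ge1$, and choose $p\le1$ with $p^3\gamma_1^k=\gamma$. The kernel $pW^{\otimes k}$ has triangle density $\gamma$. Its $B$-density is $\gamma^{m/3}\gamma_1^{2\eps k}\le\gamma^{m/3+\eps}$, which proves the first assertion.

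For the second, take the tensor product of $W$ with $(1+\vartheta x)(1+\vartheta y)$ on another copy of $\{-1,1\}$. For small $\lambda$ and $\vartheta$, this is a nonconstant kernel with values in $[0,1]$. The new factor multiplies the ratio $d_B/d_{K_3}^{m/3}$ by
$$1+\Big(\sum_{v\in V(B)}\binom{\deg v}2-m\Big)\vartheta^2+O(\vartheta^4).$$
The coefficient of $\vartheta^2$ is positive, since all degrees of $B$ are at least $2$ and some degree is larger. Fix a small $\vartheta_0>0$, and then a much smaller $\lambda>0$. The ratio is then below $1$ at $\vartheta=0$ and above $1$ at $\vartheta=\vartheta_0$, so it equals $1$ at some intermediate value. Graphs sampled from the corresponding kernel have the required densities, and they are not quasi-random because the kernel is not constant. $\qed$

\section{Concluding Remarks and Open Problems}\label{open}

\begin{itemize}

\item The obvious problem is to close the gap in Theorem \ref{triangle}. The proof of Lemma \ref{key} allows for the worst case separately at each step, and we see no way for one graph to realize all these worst cases. We expect the Gaussian construction to be optimal.

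\begin{conj}
For all $h\ge3$ and $0<\gamma<1$, we have $f_{K_h[t]}(\gamma)\ge\gamma^{(\kappa_h+o(1))t^2}$ as $t\to\infty$.
\end{conj}

\item Lemma \ref{structure} requires $s$ to be large in terms of $\gamma$. In particular, our method does not address the question of Barak and Raz, recorded in \cite{SY}, of whether $f_{K_{2,2,2}}(\gamma)\ge\gamma^{8-\eps}$ for some $\eps>0$. We also do not know whether $f_{K_{t,t,t}}(\gamma)\ge\gamma^{Ct^2}$ holds with an absolute constant $C$ for all $t$ and $\gamma$ simultaneously.

\item For $k$-uniform $H$, Mubayi \cite{M} proved that $d_{H[t]}(G)\ge2^{-O_H(t^k/\gamma)}$, and it is natural to ask for $\gamma^{O_H(t^k)}$. For the tetrahedron, the loss caused by a new vertex is a correlation of three functions rather than two. We know of no substitute for (\ref{gram}) in that setting.

\end{itemize}

\end{document}
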